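\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,mathrsfs,enumerate}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\ee}{\mathfrak e}
\newcommand{\mm}{\mathfrak m}
\newcommand{\RN}{\mathrm{RN}}
\newcommand{\du}{\partial_u}
\newcommand{\dv}{\partial_v}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{te}{Theorem}
\newtheorem*{mainte}{Main theorem}
\newtheorem{pr}[te]{Proposition}
\newtheorem{lem}[te]{Lemma}
\newtheorem{co}[te]{Corollary}

\title{Smooth gravitational collapse to extremal black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct $C^\infty$ solutions of the Einstein--Maxwell--charged scalar field system which collapse from data on $\R^3$, form an exact Schwarzschild apparent horizon, and become exactly extremal Reissner--Nordstr\"om in finite advanced time. This answers a question of Kehle and Unger, and it works in the optimal range $(\ee^2-\mm^2)M^2>1/4$. We also prove that the characteristic gluing from Schwarzschild to extremal Reissner--Nordstr\"om, which in this range exists to every finite order, never exists to infinite order.
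\end{abstract}

\maketitle

\section{The main result}

According to the third law of black hole mechanics, no regular process makes a black hole extremal in finite time. Kehle and Unger refuted this law with spherically symmetric solutions of the Einstein--Maxwell--charged scalar field system. They join exact solutions along a light cone by matching $k$ transversal derivatives, so that each finite $k$ yields a different spacetime of class $C^k$, and they asked for examples of class $C^\infty$.

We show that such examples exist whenever the parameters permit extremal collapse at all, although the corresponding matching problem with $k=\infty$ has no solution.

\begin{mainte}
Let the scalar field have charge $\ee\ne0$ and mass $\mm\ge0$, and let $M>0$.
\begin{enumerate}[\rm(a)]
\item Spherically symmetric $C^\infty$ data on $\R^3$ can collapse in finite advanced time to an exact extremal Reissner--Nordstr\"om black hole of mass $M$ if and only if $(\ee^2-\mm^2)M^2>1/4$. In this case the black hole can be made to have an exact Schwarzschild apparent horizon at an earlier time.
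\item There is no characteristic gluing of infinite order from a sphere in the exterior of a Schwarzschild black hole to an extremal Reissner--Nordstr\"om horizon.
\end{enumerate}
\end{mainte}

The inequality in (a) is the one that Lee found for gluing of finite order. The new assertions are the existence of smooth solutions and part (b). Definitions and more general statements follow in the next section.

\section{Introduction}

We write a spherically symmetric metric as $-\Omega^2du\,dv+r^2g_{S^2}$, where the cones $u=\text{const}$ are outgoing. The electromagnetic potential is $A\,du$, the charge enclosed by a sphere is $Q$, and the complex scalar field $\phi$ has the covariant derivative $D_u\phi=\du\phi+i\ee A\phi$. With the normalization of \cite{KU1,GRS}, the system consists of
\begin{align}
\dv(r\du r)=\du(r\dv r)&=-\tfrac14\Omega^2\left(1-Q^2/r^2-\mm^2r^2|\phi|^2\right),\label{r}\\
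\du\dv\log\Omega^2&=\frac{\Omega^2}{2r^2}+\frac{2\du r\,\dv r}{r^2}-\frac{\Omega^2Q^2}{r^4}-2\Re(D_u\phi\,\overline{\dv\phi}),\label{Om}\\
\dv(rD_u\phi)&=-\du r\,\dv\phi-\tfrac14\Omega^2\left(i\ee Q/r+\mm^2r\right)\phi,\label{KG}
\end{align}
Maxwell's equations
\begin{equation}\label{Max}
\dv A=-\frac{Q\Omega^2}{2r^2},\quad \dv Q=\ee r^2\Im(\phi\overline{\dv\phi}),\quad \du Q=-\ee r^2\Im(\phi\overline{D_u\phi}),
\end{equation}
and Raychaudhuri's equations
\begin{equation}\label{Ray}
\dv(\Omega^{-2}\dv r)=-r\Omega^{-2}|\dv\phi|^2,\qquad
\du(\Omega^{-2}\du r)=-r\Omega^{-2}|D_u\phi|^2.
\end{equation}
The Hawking mass $m$ is defined by $1-2m/r=-4\Omega^{-2}\du r\,\dv r$. Smooth always means $C^\infty$, and at the center it refers to the four-dimensional spacetime.

Where $\phi$ vanishes, $Q=Q_*$ and $m+Q^2/2r=M$ are constant, and by Birkhoff's theorem a region with $\du r<0$ is locally the Reissner--Nordstr\"om solution $\RN(M,Q_*)$. This is a black hole if $M>0$ and $|Q_*|\le M$. In that case
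\begin{equation}\label{sign}
-4\Omega^{-2}\du r\,\dv r=\frac{(r-r_+)(r-r_-)}{r^2},\qquad r_\pm=M\pm\sqrt{M^2-Q_*^2}.
\end{equation}
It is extremal if $|Q_*|=M$, and Schwarzschild if $Q_*=0$.

A \emph{collapse to} $\RN(M,Q_*)$ is the maximal future development of spherically symmetric data on $\Sigma\cong\R^3$ with the following properties.
\begin{enumerate}[(i)]
\item We have $\du r<0<\dv r$ on $\Sigma$ away from the center. Outside a compact set, $\Sigma$ is a static slice of $\RN(M,Q_*)$.
\item The event horizon $H$ is the future light cone of a central point in the future of $\Sigma$. In particular, $\Sigma$ does not meet the black hole.
\item After a finite advanced time, the exterior region together with a neighbourhood of $H$ coincides with the corresponding part of $\RN(M,Q_*)$.
\end{enumerate}

On a segment $\{0\}\times[0,V]$ of an outgoing cone we may assume $\Omega^2=1$. With $N=-4r\du r$ and $j(\phi)=\Im(\phi\overline{\phi'})$, the equations along the cone are
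\begin{equation}\label{cone}
r''=-r|\phi'|^2,\qquad Q'=\ee r^2j(\phi),\qquad N'=1-Q^2/r^2-\mm^2r^2|\phi|^2,
\end{equation}
and $2m=r-Nr'$. A \emph{gluing} is a smooth solution of \eqref{cone} with $r>0$ and $N>0$ such that $\phi$ is flat at $0$ and $V$. The condition $N>0$ excludes antitrapped spheres, and by \eqref{Ray} it holds in every collapse. The values of $(r,m,Q)$ at the two ends describe spheres in two Reissner--Nordstr\"om solutions, and we say that the gluing leads from the first to the second. It has \emph{order} $k\in\N\cup\{\infty\}$ if it is induced by a smooth solution near the segment with
\begin{equation}\label{order}
\du^i\phi(0,0)=\du^i\phi(0,V)=0\quad\text{for all integers }0\le i\le k.
\end{equation}

Characteristic gluing for the Einstein equations was introduced by Aretakis, Czimek, and Rodnianski \cite{ACR}. Kehle and Unger \cite{KU1} constructed gluings of each finite order $k$ from Minkowski and Schwarzschild spheres to charged horizons, for $|\ee|M$ large in terms of $k$ and $\mm/|\ee|$ small. They deduced $C^k$ counterexamples to the third law of \cite{BCH,Is}. The problem of $C^\infty$ examples is posed in \cite[Remark 1.6]{KU1}, and \cite[Remark 1.8]{KU1} observes that gluing of infinite order can be obstructed for linear equations with rapidly growing data. For a different matter model, the charged Vlasov gas, smooth examples were given in \cite{KU2}.

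Subsequent work on the scalar field concerned the admissible parameters. Reall \cite{Re} excluded extremal collapse for $\mm\ge|\ee|$. Gadioux, Reall, and Santos \cite{GRS} computed gluings of order at most two, and Schneider \cite{Sc} proved bounds on the scalar charge. Lee \cite{Le} showed that a sphere in the Schwarzschild exterior can be glued to an extremal horizon at every finite order exactly if
\begin{equation}\label{thr}
(\ee^2-\mm^2)M^2>1/4,
\end{equation}
in agreement with a conjecture of Hod and Piran \cite{HP}. Our first theorem reaches $C^\infty$ in this whole range, and for all subextremal final states as well.

\begin{te}\label{smooth}
Let $\ee\ne0$, $\mm\ge0$, $M>0$, and $|Q_*|\le M$. A smooth collapse to $\RN(M,Q_*)$ exists if and only if $|Q_*|<M$ or \eqref{thr} holds.

In this case, for any $0<M_1<r_+/2$, it can be chosen to contain a Cauchy surface whose outermost marginally trapped symmetry sphere has a spacetime neighbourhood isometric to a neighbourhood of a horizon sphere of the Schwarzschild black hole of mass $M_1$.
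\end{te}

The second theorem says that a gluing of infinite order cannot increase the radius of the \emph{inner} horizon.

\begin{te}\label{rigid}
If there is a gluing of infinite order from a sphere in the exterior of a black hole $\RN(M_0,Q_0)$ to the event horizon of a black hole $\RN(M,Q_*)$, then $r_-(M,Q_*)\le r_-(M_0,Q_0)$.
\end{te}

Along such a gluing $r$ increases, so that $r_+(M,Q_*)>r_+(M_0,Q_0)$. This gives part (b) of the main theorem:

\begin{co}
No gluing of infinite order leads from the exterior of a Reissner--Nordstr\"om black hole to an extremal horizon, or from the exterior of a Schwarzschild black hole to a charged horizon.
\end{co}

Hence the event horizon of a smooth collapse to a charged black hole cannot pass through an exact Schwarzschild exterior region of positive mass. In our examples a weak outgoing wave travels along the early part of the horizon and separates it from the Schwarzschild region. Theorem \ref{rigid} does not decide whether a gluing of infinite order can start at a Minkowski sphere, and theorem \ref{smooth} does not depend on this.

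In section 3 we reduce the existence of smooth spacetimes to gluing of one fixed finite order. Section 4 supplies the gluings. In section 5 we prove theorem \ref{rigid} and the necessity of \eqref{thr}.

\section{Construction of the spacetimes}

We use two standard facts.
\begin{enumerate}[(A)]
\item Consider smooth data with $r>0$ which satisfy the constraints on $\{0\}\times[0,V]$ and on an ingoing segment through one of its ends. They determine a unique smooth solution in a strip $|u|\le\delta$, $0\le v\le V$, or in the corresponding half of it if the ingoing segment is one-sided. See \cite{KU1,Lu}.
\item Smooth Cauchy data have a unique smooth maximal development, and Cauchy stability holds with a fixed number $s$ of derivatives. That is, if $K$ is a compact subset of the development, then smooth data which are sufficiently $C^s$-close to the given ones have a smooth development which contains $K$ and is $C^2$-close to the given one there. For spherically symmetric data the identification respects the symmetry. This is the theory of quasilinear wave equations in wave and Lorenz gauge, see \cite[Chapter 7]{HE}, \cite{Ri}, and its use in \cite{KU1}.
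\end{enumerate}

On the ingoing cone through either end of a gluing we can arrange $\Omega^2=1$ and $A=0$ by changing $u$ and the gauge. This does not affect \eqref{order}. If $\du^i\phi$ vanishes at that end for $i\le k$, then the constraints and the $u$-derivatives of \eqref{r}--\eqref{Max}, which are ordinary differential equations in $v$, determine $\du^i\phi(0,v)$ for $i\le k$. Consequently, in \emph{every} solution that induces a gluing of order $k$, the conditions \eqref{order} at one end imply those at the other.

\begin{te}\label{insert}
Consider smooth spherically symmetric data on an open ball $B$ with the following properties.
\begin{itemize}
\item An outer collar of $B$ is the part $|r-r_0|<\tau$ of a static slice of $\RN(M_0,0)$, where $0\le2M_0<r_0-\tau$.
\item The outgoing cone through the sphere $S=\{r=r_0\}$ of the collar, followed to the past, has a vertex in the development of $B$, and $\du r<0$ between this vertex and $S$.
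\end{itemize}
Suppose that for all $M_0'>M_0$ close to $M_0$ there is a gluing of order $s+1$ from the sphere of radius $r_0$ in $\RN(M_0',0)$ to the event horizon of $\RN(M,Q_*)$.

Then there is a smooth collapse to $\RN(M,Q_*)$. It has a Cauchy surface $\Sigma'$ which contains the part of $B$ inside the collar with its given data, and $\dv r>0$ on the rest of $\Sigma'$.
\end{te}

The unmatched derivatives at $S$ will be cut off on a spacelike slice. This leaves two errors, in the mass and in the charge, which we remove by a degree argument as is customary in spacelike gluing since Corvino \cite{Co}.

\begin{proof}
\emph{Data on the collar.} We use slices tangent to a spacelike $\nabla r$, parametrized by $r$, and the gauge in which the potential pulls back to zero. Let $\Pi$ be the covariant derivative of $\phi$ along the future unit normal. The induced metric is $(1-2m/r)^{-1}dr^2+r^2g_{S^2}$. The second fundamental form vanishes on the spheres, and by the momentum constraint its radial eigenvalue is $r\Re(\overline\Pi\,\partial_r\phi)$, up to the sign convention. The other constraints are
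\begin{equation}\label{con}
\begin{split}
\partial_rm&=\frac{r^2}2\left(|\Pi|^2+\Big(1-\frac{2m}r\Big)|\partial_r\phi|^2+\mm^2|\phi|^2\right)+\frac{Q^2}{2r^2},\\
\partial_rQ&=\ee r^2\Big(1-\frac{2m}r\Big)^{-1/2}\Im(\phi\overline\Pi).
\end{split}
\end{equation}
Given a small smooth pair $(\phi,\Pi)$ with compact support in the collar, we integrate \eqref{con} outwards from the values $(M_0,0)$ at $r_0-\tau$. This yields smooth data on $B$ which are unchanged inside the collar. They depend continuously in $C^s$ on $(\phi,\Pi)\in C^{s+1}\times C^s$. By (B) there is an open neighbourhood $\mathscr V$ of zero in $C^{s+1}\times C^s$ such that for smooth pairs in $\mathscr V$ the cone through $S$ still has a regular vertex in the past, with $\du r<0$ up to $S$.

Fix a real test function $\psi\ne0$ on $(r_0-\tau,r_0-\tau/2)$. For small real $a,b$ let $\Gamma(a,b)$ be the value of $(m,Q)$ at $r_0$ for the pair $(a\psi,ib\psi)$. By \eqref{con}, $\Gamma(a,0)=(M_0+h(a^2),0)$, where $h$ is smooth, $h(0)=0$, and $h'(0)>0$. At $b=0$ the $b$-derivative of the second component is
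\[
-\ee a\int r^2\psi^2(1-2m/r)^{-1/2}\,dr.
\]
Thus $\Gamma'(a,0)$ is invertible for small $a>0$. We fix such a value $a_0$, so small that $(a_0\psi,0)\in\mathscr V$ and that the hypothesis applies to $M_0'=M_0+h(a_0^2)$.

\emph{The solution near the horizon.} Take a gluing of order $s+1$ for this $M_0'$. Extend it with $\phi=0$ to a slightly larger interval, and apply (A) with $\phi=0$ on the ingoing cone through the right end. We obtain a smooth solution in a strip $|u|\le\delta$, and we may assume $\du r<0$ there. By uniqueness, $\phi=0$ for $v\ge V$. Hence we can attach the part $v\ge V$ of the exterior of $\RN(M,Q_*)$ and of a neighbourhood of its horizon $u=0$. Call the resulting smooth solution $\mathscr S$.

In $\mathscr S$ we have $\du^i\phi(0,v)=0$ for $i\le s+1$ and $v\le0$. Let $(\phi_1,\Pi_1)$ be the data on the slice $\sigma$ through $(0,0)$ which is tangent to $\nabla r$. They are smooth, and
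\[
\phi_1=O(|r-r_0|^{s+2}),\qquad \Pi_1=O(|r-r_0|^{s+1}).
\]
Let $\chi$ be a test function on $(-1,1)$ which equals $1$ on $[-\frac12,\frac12]$, and put $\chi_\eps(r)=\chi((r-r_0)/\eps)$. By Leibniz's rule, $\chi_\eps(\phi_1,\Pi_1)\to0$ in $C^{s+1}\times C^s$ as $\eps\to0$.

\emph{Matching.} Let $\Gamma_\eps(a,b)$ be the value of $(m,Q)$ at $r_0$ for the pair
\begin{equation}\label{pair}
(a\psi,ib\psi)+\chi_\eps(\phi_1,\Pi_1).
\end{equation}
The maps $\Gamma_\eps$ are continuous and converge to $\Gamma$ uniformly near $(a_0,0)$. Since $\Gamma$ is a local diffeomorphism there, Brouwer's degree gives $(a_\eps,b_\eps)\to(a_0,0)$ with $\Gamma_\eps(a_\eps,b_\eps)=(M_0',0)$. Fix $\eps$ so small that the corresponding pair \eqref{pair} lies in $\mathscr V$. The new data on $B$ and the data on $\sigma$ have the same $(\phi,\Pi)$ near $r_0$ and the same $(m,Q)$ at $r_0$. By uniqueness for \eqref{con} they coincide in a neighbourhood of $S$.

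\emph{The spacetime.} Follow the new data on $B$ from the center to a sphere just beyond $S$, and continue from there along a smooth spacelike curve in $\mathscr S\cap\{u<0\}$. On this curve we let $u$ decrease so slowly that it stays in the strip until $v=V$, and afterwards we let it join a static slice. This defines smooth data on $\Sigma'\cong\R^3$. Let $\mathscr M$ be their maximal development in both time directions.

By uniqueness, $\mathscr M$ contains all points of $\mathscr S$ in the future of $\Sigma'$ with $u<\delta'$, for some $\delta'>0$. It also contains the development of a ball in $B$ which reaches beyond $S$. Hence it contains the whole outgoing cone $H$ through $S$ with its vertex, and $\du r<0$ on $H$. The outgoing cones before $H$ reach the complete null infinity of $\RN(M,Q_*)$. On $H$ we have $r\le r_+$, and by the second equation in \eqref{Ray} the same is true in its future. Thus $H$ is the event horizon, and (iii) holds.

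Finally, keep $\Sigma'$ outside a sphere just beyond $S$, and continue it inwards as a spacelike hypersurface which runs slightly in the past of $H$ and closes smoothly at the center. The resulting $\Sigma$ bounds a compact region with $\Sigma'$ and is again a Cauchy surface of $\mathscr M$, so (ii) holds. We have $\du r<0$ on $\Sigma$ if the new part is close enough to $H$. Every outgoing cone before $H$ eventually has $\dv r>0$, so by \eqref{Ray} it has $\dv r>0$ throughout. This proves (i). It also proves the last assertion, because $\dv r>0$ on the collar.
\end{proof}

\section{Construction of the gluings}

The hypothesis of theorem \ref{insert} is provided by the next proposition. The extremal case with Schwarzschild initial spheres is due to Lee \cite{Le}, and for large $|\ee|M$ and small $\mm$ such gluings go back to \cite{KU1}. We include a proof because we need all final charges, arbitrary $\mm$, and the sign of $N$.

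\begin{pr}\label{finite}
Let $\RN(M,Q_*)$ be a black hole such that $|Q_*|<M$ or \eqref{thr} holds, and let $0\le2M_0<r_0<r_+$. For each $k\in\N$ there is a gluing of order $k$ from the sphere of radius $r_0$ in $\RN(M_0,0)$ to the event horizon of $\RN(M,Q_*)$.
\end{pr}

We first deduce the existence of the spacetimes.

\begin{proof}[Proof of existence in theorem \ref{smooth}]
Apply theorem \ref{insert} and proposition \ref{finite} to a flat ball, with $0<\tau<r_0<2M_1$. This gives a smooth collapse to $\RN(M_1,0)$. Let $u=0$ be its horizon, and choose $v_1<v_2$ in the Schwarzschild region. For small $\delta$, the cones with $|u|<\delta$ extend from the center to $v=v_2$ and satisfy $\du r<0$ and $r<r_+$. Their parts with $v>v_1$ are exactly Schwarzschild.

Choose a smooth spacelike ball $B$ in this region whose center lies on $u=\delta/2$. We let it cross $u=0$ at some $v\in(v_1,v_2)$ and end in $u<0$ with a short piece of a static slice. Then $B$ satisfies the hypotheses of theorem \ref{insert} with $M_0=M_1$ and some $r_0\in(2M_1,r_+)$. A second application of theorem \ref{insert} and proposition \ref{finite} gives a smooth collapse to $\RN(M,Q_*)$. The data near the sphere $B\cap\{u=0\}$ are unchanged, so this sphere has a Schwarzschild neighbourhood. All symmetry spheres of $\Sigma'$ outside it have $\dv r>0$.
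\end{proof}

The charge will be delivered by many weak dilates of one wave packet. For constants $\kappa>0$, $\mu\ge0$ and a function $\Phi$ on $(0,\infty)$ we put
\[
J(v)=\int_v^\infty j(\Phi)\,dw,\qquad E(v)=\int_v^\infty(w-v)|\Phi'(w)|^2\,dw,
\]
\[
W=2\kappa J-2E-\mu^2|\Phi|^2.
\]
For $\kappa=\ee M$ and $\mu=\mm M$, the function $W$ is the quadratic part of $N'$ near an extremal horizon.

\begin{lem}\label{packet}
For each $\theta>0$ there are $\rho>1$ and a test function $\Phi$ on $(1,\rho)$ with $j(\Phi)\ge0$, $J(0)=1$, and $E(0)\le\theta$. If $\kappa^2-\mu^2>1/4$, we can achieve in addition that, for some $c>0$,
\begin{equation}\label{pos}
\int_0^vW(w)\,dw\ge c\min(v,\rho)\quad\text{for all }v\ge0.
\end{equation}
\end{lem}

\begin{proof}
The first assertion does not involve $\kappa$ and $\mu$, so we may assume $\kappa^2-\mu^2>1/4$. The function
\[
\Lambda(\gamma,\omega)=\kappa\omega-\frac{\gamma^2+\omega^2}{1+2\gamma}-\gamma\mu^2
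\]
is concave for $\gamma\ge0$, and $\Lambda(\frac12,\kappa)=\frac12(\kappa^2-\mu^2-\frac14)>0$. Fix $\gamma_1>\frac12$ with $\Lambda(\gamma_1,\kappa)>0$, and fix $0<\omega_0<\min(\kappa,\theta)$. Then $\Lambda$ is positive on the segment from $(0,\omega_0)$ to $(\gamma_1,\kappa)$. Let $(\gamma(t),\omega(t))$ be a smooth path on this segment with speed at most $\eta$ which rests at the first end for $t\le0$ and at the second for large $t$. We begin with
\[
\Phi(e^t)=\exp\Big(-\int_0^t(\gamma+i\omega)\Big).
\]
Then $vj(\Phi)=\omega|\Phi|^2$, and differentiation gives
\[
vW'(v)=-2|\Phi(v)|^2\left(\kappa\omega(t)-y(t)-\gamma(t)\mu^2\right),\qquad v=e^t,
\]
where
\[
y(t)=\int_t^\infty(\gamma^2+\omega^2)(t')\exp\Big(-\int_t^{t'}(1+2\gamma)\Big)dt'
=\frac{\gamma(t)^2+\omega(t)^2}{1+2\gamma(t)}+O(\eta)
\]
uniformly in $t$. For small $\eta$ we get $W'<0$. Since $W$ tends to zero at infinity, $W>0$.

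Next multiply $\Phi$ by a fixed real cutoff, translated so that it vanishes for $t\le-L-1$ and equals $1$ for $t\ge-L$. This preserves $j(\Phi)\ge0$ and does not change $W$ on $v\ge e^{-L}$. For $v\le e^{-L}$ we have $J\ge\omega_0L$ and $E\le\omega_0^2L+C$, with $C$ independent of $L$. For large $L$ it follows that $E(0)<\theta J(0)$ and that $W>0$ on $[0,\infty)$. In particular, $\int_0^vW\ge c'\min(v,1)$ for some $c'>0$.

Finally multiply by $\zeta(v/R)$, where $\zeta$ is real and smooth, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$. As $|\Phi|+v|\Phi'|=O(v^{-\gamma_1})$, this changes $J$, $E$, and $W$ by $O(R^{-2\gamma_1})$ uniformly. For $v\le2R$ the integral $\int_0^vW$ therefore changes by $O(R^{1-2\gamma_1})\min(v,1)$, and for $v\ge2R$ the new $W$ vanishes. Since $\gamma_1>\frac12$, a lower bound $\frac12c'\min(v,1)$ and the inequality $E(0)<\theta J(0)$ survive for large $R$. A constant factor and a dilation now give the lemma.
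\end{proof}

As in \cite{KU1}, we solve Raychaudhuri's equation backwards and match the transversal derivatives with the Borsuk--Ulam theorem. We use it in the following form \cite[\S4]{De}: if $U\subseteq\R^{2k+1}$ is a bounded symmetric open neighbourhood of zero, then every continuous odd map $\partial U\to\R^{2k}$ has a zero.

\begin{proof}[Proof of proposition \ref{finite}]
By complex conjugation and a change of sign of $(Q,A)$ we may assume $\ee>0$ and $Q_*\ge0$. We always solve \eqref{cone} with $r(V)=r_+$, $r'(V)=0$, and $Q(V)=Q_*$.

\emph{The charge.} If $Q_*=0$, let $V=1$, let $U$ be the unit ball of $\R^{2k+1}$, and omit this step. Otherwise put $\kappa=\ee r_+$, $\mu=\mm r_+$, and $R^2=8/\kappa$. Choose $\theta\le\kappa/8$ so small that
\[
r_2:=r_+(1-\theta R^2)>\max(r_0,r_+/2),
\]
and such that $r_2>Q_*$ in the subextremal case. Take $\Phi$ from lemma \ref{packet}, with \eqref{pos} in the extremal case.

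Let $\ell$ be a large integer, $n=(2k+1)\ell$, and $V=\rho^n$. For $\alpha\in\R^{2k+1}$ with $|\alpha|\le R$, form $a_0,\dots,a_{n-1}$ by repeating each coordinate of $\alpha/\sqrt\ell$ exactly $\ell$ times. Then $\sum a_i^2=|\alpha|^2$ and $|a_i|\le\eps:=R/\sqrt\ell$. Put
\[
\phi(v)=\sum_{i=0}^{n-1}a_i\Phi(v/\rho^i).
\]
The summands have disjoint supports. From
\begin{equation}\label{rint}
r(v)=r_+-\int_v^V(w-v)r|\phi'|^2\,dw
\end{equation}
we get $r_2\le r\le r_+$ on $[0,V]$. The function $Q$ is nondecreasing, and $Q(0)\le Q_*-\ee r_+^2|\alpha|^2/4$, which is negative for $|\alpha|=R$. Hence
\[
U=\{\alpha:|\alpha|<R,\ Q(0)>0\}
\]
is a bounded symmetric open neighbourhood of zero. For $\alpha\in\partial U$ we have $Q=0$ on $[0,1]$ and $0\le Q\le Q_*$ everywhere.

\emph{The initial radius.} Put $T^2=2r_+/r_0$. Choose real test functions $b_1,\dots,b_{2k+1}$ with disjoint supports in $(\frac12,1)$ such that $\int(b_i')^2=1$ and $\mm r_+T\sup|b_i|\le\frac12$. For $\alpha\in\partial U$ and $t\ge0$ we now set
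\[
\phi=t\sum_i\frac{\alpha_i}{|\alpha|}b_i\quad\text{on }[0,1].
\]
This changes neither $Q$ nor the solution on $[1,V]$. For $t=0$ we have $r(0)>r_0$. By Sturm's comparison theorem, the $t$ for which $r>0$ on $[0,1]$ form an interval, on which $r(0)=\min r$ is strictly decreasing. On this interval \eqref{rint} gives $r(0)\le r_+-t^2r(0)/2$. Hence it contains exactly one $t=t(\alpha)$ with $r(0)=r_0$, and $t(\alpha)\le T$. By uniqueness, $t(\alpha)$ is even and continuous. We have $r'(0)>0$ because $r_0<r_+$, and we put
\[
N(0)=(r_0-2M_0)/r'(0)>0,
\]
so that $m(0)=M_0$.

\emph{The sign of $N$.} On $[0,1]$ we have $N'\ge\frac34$. In the subextremal case, $N'\ge1-Q_*^2/r_2^2-\mu^2\eps^2\sup|\Phi|^2>0$ on $[1,V]$ for large $\ell$.

Now let $Q_*=r_+=M$. Put $\sigma_i=\sum_{l\ge i}a_l^2$. Let $\delta\in(0,1)$ be small, take $\ell$ so large that $\eps\le\delta/2$, and let $p$ be the least index with $\sigma_p\le\delta$. We claim that
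\begin{equation}\label{claim}
N'(v)\ge\sum_{l\ge p}a_l^2\left(W-C\delta\,\mathbf 1_{[0,\rho)}\right)(v/\rho^l),\qquad0\le v<V.
\end{equation}
Here and below the constants depend only on $\Phi$, $\kappa$, and $\mu$. For $v\le1$ the claim holds as soon as $\delta\sup W\le\frac34$. For $\rho^i\le v<\rho^{i+1}$ write
\[
x=1-\frac QM=\kappa\int_v^V\frac{r^2}{M^2}j(\phi)\,dw,\qquad
z=1-\frac rM=\int_v^V(w-v)\frac rM|\phi'|^2\,dw,
\]
so that $1-Q/r=(x-z)/(1-z)$. We have $r/M=1+O(\sigma_i)$ on $[\rho^i,V]$. If $i\ge p$, this gives
\[
N'=2(x-z)-\mu^2|\phi|^2+O(\sigma_i^2)=\sum_{l\ge i}a_l^2W(v/\rho^l)+O(\sigma_i^2).
\]
Since $\sigma_i^2\le\delta\sum_{l\ge i}a_l^2$ and the terms with $l<i$ in \eqref{claim} vanish, the claim follows.

If $i<p$, then $\sigma_p>\delta-\eps^2\ge\eps$. A packet with index $l>i$ contributes at least $(\kappa/4-\theta)a_l^2\ge\kappa a_l^2/8$ to $x-z$, and the packet with index $i$ contributes at least $-\theta\eps^2$. Let $g$ be the total contribution of the packets with $l\ge p$, minus $\theta\eps^2$. Then $0\le g\le x-z\le1-Q/r\le1$ and
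\[
2g=\sum_{l\ge p}a_l^2W(v/\rho^l)+O(\sigma_p^2).
\]
Hence $1-Q^2/r^2\ge2g-g^2$. Both $g^2$ and $\mm^2r^2|\phi|^2$ are $O(\sigma_p^2)$, and \eqref{claim} follows again.

We choose $\delta$ such that also $C\delta\le c$. Integrating \eqref{claim} and using \eqref{pos}, we get $N(v)\ge N(0)>0$.

\emph{The transversal derivatives.} Each $\alpha\in\partial U$ now gives a gluing between the required spheres. Consider the solution with $\phi=0$, $\Omega^2=1$, and $A=0$ on $v=0$. The map
\[
\partial U\to\C^k,\qquad\alpha\mapsto\left(\du^i\phi(0,V)\right)_{1\le i\le k},
\]
is continuous because it is computed by ordinary differential equations. It is odd because the system is invariant under $\phi\mapsto-\phi$. A zero of this map is a gluing of order $k$.
\end{proof}

\section{The obstructions}

A gluing of infinite order is rigid because the solution is analytic in $u$, even though it is only smooth in $v$. Put
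\[
X=(r,\log\Omega^2,\phi,Q,A,\du r,\du\log\Omega^2,\du\phi),\qquad Y=(\dv r,\dv\log\Omega^2,\dv\phi),
\]
with complex entries split into real and imaginary parts. Equations \eqref{r}--\eqref{Max} give a system
\begin{equation}\label{sys}
\dv X=F(X,Y),\qquad\du Y=G(X,Y),
\end{equation}
where $F$ and $G$ are real analytic for $r>0$. The next lemma follows from the classical iteration for the Goursat problem.

\begin{lem}\label{analytic}
Let $I$ be an interval, and let $(X,Y)$ be a smooth solution of \eqref{sys} on $I\times[0,V]$ with $r>0$. If $X(\cdot,0)$ is real analytic on $I$, then so is $X(\cdot,V)$.
\end{lem}

\begin{proof}
Fix $u_1\in I$, and let $D\subseteq\C$ be the closed disc of radius $\delta$ about $u_1$. Consider the continuous functions $Z$ on $D\times[0,V]$ which are holomorphic in $u$ and satisfy $|Z(u,v)-Y(u_1,v)|\le\eta$. If $\eta$ and $\delta$ are small, Gronwall's inequality shows that
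\[
\dv X_Z=F(X_Z,Z),\qquad X_Z(u,0)=X(u,0),
\]
has a solution on $[0,V]$ close to $X(u_1,\cdot)$. It is holomorphic in $u$ and Lipschitz in $Z$ for the uniform norm, with a constant independent of $\delta$. After decreasing $\delta$, the map
\[
Z\mapsto Y(u_1,v)+\int_{u_1}^uG(X_Z,Z)(u',v)\,du'
\]
is therefore a contraction of this set of functions.

The same is true with $D\cap I$ in place of $D$ and without holomorphy. There, for small $\delta$, the unique fixed point is $Y$. Thus $(X,Y)$ is near $u_1$ the restriction of a function holomorphic in $u$.
\end{proof}

We now continue the solution far beyond the gluing cone, into the interior of the first black hole. The a priori bounds needed for this are a special case of Kommemi's extension principle \cite{Ko}, and we derive them directly.

\begin{proof}[Proof of theorem \ref{rigid}]
Write $r_\pm$ for the radii of $\RN(M,Q_*)$ and $r^0_\pm$ for those of $\RN(M_0,Q_0)$. Suppose that $r_-^0<r_-$, and choose $r_1>0$ with $r_-^0\le r_1\le r_+^0$ and $r_1<r_-$.

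We prescribe the gluing on $u=0$. On $v=0$ we prescribe the ingoing cone of $\RN(M_0,Q_0)$, that is,
\[
\phi=0,\quad\Omega^2=1,\quad A=0,\quad Q=Q_0,\quad r=r(0,0)+u\,\du r(0,0),
\]
for $0\le u\le u_*$, where $r(u_*,0)=r_1$. By (A) there is a smooth solution on a maximal rectangle $[0,u_0)\times[0,V]$ with $0<u_0\le u_*$. Since the gluing has infinite order, $\phi(\cdot,V)$ is flat at $0$. By lemma \ref{analytic} it vanishes identically. Hence $Q$ and $m+Q^2/2r$ are constant on $v=V$, and \eqref{sign} holds there.

Put $\nu=-\du r$ and $\lambda=\dv r$. By \eqref{Ray} and $N>0$ we have
\begin{equation}\label{mono}
0<\Omega^2\le C\nu,\qquad\lambda\le C\Omega^2
\end{equation}
on the rectangle, and in particular $r\le r_+$. Since $\Omega^{-2}\lambda$ is nonincreasing in $v$, the function $r(u,\cdot)$ has its minimum at an end. If $r(u,V)<r(u,0)$, then $\lambda(u,V)<0$, and \eqref{sign} gives $r(u,V)>r_-$. Thus $r\ge r_1$ on the rectangle.

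We show that $(X,Y)$ is bounded. By \eqref{r} and \eqref{mono}, $\dv(r\nu)\le\Omega^2/4\le C\nu$. So $\nu$ and $\Omega^2$ are bounded, and $\lambda$ is bounded above. As $\du(r\lambda)\ge-\Omega^2/4$, it is also bounded below. Integrating \eqref{r} in either direction, we find that the integrals of $\Omega^2Q^2$, and hence those of $\Omega^2(1+|Q|)$, over all coordinate segments are uniformly bounded. Equation \eqref{KG} is equivalent to
\[
D_u(r\dv\phi)=-\lambda D_u\phi+\tfrac14\Omega^2(i\ee Q/r-\mm^2r)\phi.
\]
Let $P_0,P_1,P_2$ be the suprema of $|\phi|,|D_u\phi|,|\dv\phi|$ on a compact subrectangle $[u_1,u_2]\times[0,V]$ with $u_2-u_1\le\delta$. Let $K$ bound $|\phi|+|\dv\phi|$ on $u=u_1$. Integration of $\du|\phi|\le|D_u\phi|$ and of the two forms of \eqref{KG} yields
\[
P_0\le K+\delta P_1,\qquad P_1\le C(P_0+P_2),\qquad P_2\le C(K+\delta P_1+P_0).
\]
For a fixed small $\delta$ this implies $P_0+P_1+P_2\le CK$, and finitely many steps cover the rectangle. Now \eqref{Max} bounds $Q$ and $A$, and \eqref{Om} bounds $\log\Omega^2$ and its first derivatives.

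The higher derivatives of $(X,Y)$ satisfy linear systems with bounded coefficients, so they are bounded as well. The solution thus extends smoothly to $u=u_0$, and (A) shows that $u_0=u_*$.

By the choice of $r_1$ we have $\lambda(u_*,0)\le0$. Then \eqref{Ray} gives $\lambda\le0$ on the whole cone $u=u_*$, and so $r(u_*,V)\le r_1<r_-$. But now \eqref{sign} gives $\lambda(u_*,V)>0$, a contradiction.
\end{proof}

It remains to see that \eqref{thr} is necessary. For gluings this is part of Lee's theorem \cite{Le}. The horizon of a collapse need not contain a Schwarzschild sphere, so we give the short argument for a cone with a vertex.

\begin{proof}[Proof of necessity in theorem \ref{smooth}]
Consider a smooth collapse with $Q_*=M$, the other sign being symmetric. Parametrize $H$ affinely with the vertex at $v=0$, and choose $V$ in the extremal region. Then \eqref{cone} holds, $r\le M$, and $N(V)>0$ by (i) and \eqref{Ray}. Put $q=Q/r$ and
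\[
\mathscr H=N-2v(1-q)+v^2r'/r.
\]
Regularity at the vertex gives $\mathscr H(0+)=0$, and $\mathscr H(V)=N(V)$. From \eqref{cone} we compute
\[
\mathscr H'=-(1-q-vr'/r)^2+2\ee rv\,j(\phi)-v^2|\phi'|^2-\mm^2r^2|\phi|^2.
\]
Where $\phi\ne0$ we have $|\phi'|^2=(|\phi|')^2+j(\phi)^2/|\phi|^2$. Therefore
\[
\mathscr H'\le(\ee^2-\mm^2)r^2|\phi|^2-v^2(|\phi|')^2
\]
almost everywhere. Since $\phi(V)=0$, Hardy's inequality gives
\[
0<N(V)\le\int_0^V\left((\ee^2-\mm^2)r^2-\tfrac14\right)|\phi|^2\,dv,
\]
and \eqref{thr} follows.
\end{proof}

\end{document}
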